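# Linear-size spectral sparsifiers in deterministic NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every weighted graph, and more generally every sum of positive semidefinite n×n matrices, has a (1±ε) spectral sparsifier with O(n/ε²) terms. We compute one deterministically in polylogarithmic time with polynomially many processors. The main tool extends the value-function method of Giliberti and Harris from finite automata to automata whose states are vectors. The same tool gives deterministic NC algorithms for the matrix Khintchine bound and for Spencer's theorem.

## 1. The problem and the results

Given positive semidefinite (PSD) matrices $B_1,\dots,B_m\in\mathbb Q^{n\times n}$ with sum $B$, an *ε-sparsifier* is a vector $w\ge0$ with
$$(1-\varepsilon)B\preceq\sum_i w_iB_i\preceq(1+\varepsilon)B .$$
Its size is the number of nonzero $w_i$. When the $B_i$ are the edge Laplacians of a graph, this is spectral graph sparsification, which in particular preserves all cuts.

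**Problem.** Can sparsifiers of linear, or even near-linear, size be computed in deterministic NC?

### Previous results

The literature below is cited from memory.

- **Deterministic and sequential.** Batson, Spielman and Srivastava (2009) achieve the optimal size $O(n/\varepsilon^2)$. De Carli Silva, Harvey and Sato (2016) extend this to arbitrary rank. These algorithms take polynomially many adaptive steps, as do those of Zouzias (2012) and Lau, Wang and Zhou (2025).
- **Randomized.** Spielman and Srivastava (2008) obtain size $O(n\log n/\varepsilon^2)$ by independent sampling, which parallelizes. Fast randomized algorithms for linear size are due to Lee and Sun (2015, 2017) and Jambulapati, Reis and Tian (2024).
- **Deterministic and parallel.** Doron, Murtagh, Vadhan and Zuckerman (2020) sparsify graphs to $O(n^{1+2/k}\log n/\varepsilon^2)$ edges by $k$-wise independent sampling. Trying all seeds gives size $O(n^{1+\alpha}/\varepsilon^2)$ in NC for each fixed $\alpha>0$. Near-linear size costs quasipolynomial work by this route.

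The last bound is the best deterministic NC bound I know of, even for graphs and constant ε.

### New results

**Theorem 1 (main).** An ε-sparsifier of size $O(n/\varepsilon^2)$ can be computed in deterministic NC. The matrices may have any rank, and $\varepsilon\in(0,1)$ is part of the input.

**Theorem 2.** Given symmetric $A_1,\dots,A_m\in\mathbb Q^{n\times n}$, the following can be computed in deterministic NC.

(a) Signs $x_i$ with $\|\sum x_iA_i\|\le31\sqrt{\lceil\log_22n\rceil}\,\|\sum A_i^2\|^{1/2}$.

(b) If all $\|A_i\|\le1$ and $p\in[0,1]^m$ is given, a vector $z\in\{0,1\}^m$ with
$$\Big\|\sum(z_i-p_i)A_i\Big\|=O\big(\sqrt{\mu\log 2n}+\log 2n\big),\qquad \mu=\Big\|\sum p_iA_i^2\Big\|.$$

Derandomizations of matrix concentration by pessimistic estimators (Wigderson–Xiao 2008) are sequential. The matrix expander Chernoff bound (Garg–Lee–Song–Srivastava 2018) gives a polynomial-size sample space only for logarithmically many summands.

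**Theorem 3.** Given a rational $A\in[-1,1]^{n\times n}$, signs $x$ with $\|Ax\|_\infty=O(\sqrt n)$ can be computed in deterministic NC.

The best NC bound I know is $O(\sqrt{n\log n})$ (Mahajan–Ramos–Subrahmanyam 2001; work-efficiently, Ghaffari–Grunau). Spencer's $O(\sqrt n)$ bound was attained by randomized algorithms (Bansal; Lovett–Meka) and by sequential ones (Bansal–Spencer; Levy–Ramadas–Rothvoss).

### Method and credit

Giliberti and Harris fool a finite automaton by repeatedly concatenating and thinning distributions on input strings. Their key idea is that thinning need only preserve the *value* of each state, meaning its expected final weight under a random suffix. They build on Nisan, Karger–Koller, Mahajan–Ramos–Subrahmanyam, and Braverman–Rao–Raz–Yehudayoff.

A finite automaton storing a running matrix sum has exponentially many states, so their theorem does not apply directly. We proceed in three steps.

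1. We run their scheme on vector states with quadratic weights (§3). The values of infinitely many states then fit into one PSD matrix.
2. We show that one such automaton controls $\|\sum y_iA_i\|$ up to logarithmic factors (§4). The use of a matrix product that is unitary on the imaginary axis is inspired by the multivariate Golden–Thompson inequality of Sutter, Berta and Tomamichel, and its use by Garg et al.
3. We remove the logarithmic losses with a walk of polylogarithmically many steps (§5). We use the partial-colouring approach of Reis and Rothvoss (2020), with a truncation of the Lee–Sun (2017) potential $\operatorname{tr}\exp((uI-X)^{-1})$.

## 2. Conventions

Inputs are rationals written in binary. NC means uniform Boolean circuits of polynomial size and polylogarithmic depth. The norms $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms. We write $A(y)=\sum_i y_iA_i$, and similarly for other families. A *list* is a nonempty multiset with the uniform distribution.

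We use four standard facts.

**(F1)** Iterated sums and products, inverses, ranks and characteristic polynomials of rational matrices are exactly computable in NC (Csanky; Berkowitz; Mulmuley). So is the test $M\succeq0$ for symmetric $M$, since it holds iff $\det(tI+M)$ has no negative coefficient.

**(F2)** (Bernstein.) A real polynomial $f$ of degree at most $K$ satisfies $|f'(0)|\le K\max_{[-1,1]}|f|$.

**(F3)** (Hölder.) Let $R\succeq0$. Any product of $j\ge1$ copies of $R$ and matrices $\Delta_1,\dots,\Delta_k$, in any order, has trace at most $\operatorname{tr}(R^j)\prod\|\Delta_i\|$ in absolute value.

**(F4)** (Golden–Thompson.) For symmetric $M,\Delta$, we have $\operatorname{tr}e^{M+\Delta}\le\operatorname{tr}(e^Me^\Delta)$.

Polylogarithmically many NC stages compose to an NC algorithm, provided the data passed between them has length bounded by a fixed polynomial.

## 3. Fooling automata with vector states

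The state is a row vector $v\in\mathbb R^D$. Reading the sign $y_t$ changes it to $vG_t(y_t)$. The weight of a final state $v$ is $vWv^T$.

**Proposition 4.** Let $G_t(\pm1)$, $1\le t\le m$, and $W\succeq0$ be rational $D\times D$ matrices. Put $G(y)=G_1(y_1)\cdots G_m(y_m)$. In NC one can compute a list $\mathcal D$ of sign vectors with
$$\mathbb E_{y\in\mathcal D}\,G(y)WG(y)^T\preceq\tfrac32\,\mathbb E_{y\in\{\pm1\}^m}\,G(y)WG(y)^T .$$

*Proof.* Define the value matrices
$$V_m=W,\qquad V_{t-1}=\tfrac12\sum_{y=\pm1}G_t(y)V_tG_t(y)^T .$$
This recursion is linear, so all $V_t$ are computable in NC from iterated products of $D^2\times D^2$ matrices.

For a sign string $y$ indexed by an interval $(a,b]$, put
$$G_{a,b}(y)=G_{a+1}(y_{a+1})\cdots G_b(y_b),\qquad Z_{a,b}(y)=G_{a,b}(y)V_bG_{a,b}(y)^T .$$
Let $\eta=1/(10m)$ and $N=D^3/\eta^4$. Find a prime $p\in[N^2/\eta,\,2N^2/\eta]$ by exhaustive search.

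For each interval $(a,b]$ in a balanced binary tree on $(0,m]$, we build a list $\mathcal D_{a,b}$ of at most $N$ strings with
$$\mathbb E_{\mathcal D_{a,b}}Z_{a,b}\preceq(1+4\eta)^{b-a-1}V_a. \tag{1}$$
At the root this proves the proposition, because $e^{0.4}<3/2$. At a leaf, take both signs.

*Concatenate.* Given the lists for $(a,b]$ and $(b,c]$, let $E=\mathcal D_{a,b}\times\mathcal D_{b,c}$ and $Z=Z_{a,c}$. We have $Z(y,y')=G_{a,b}(y)Z_{b,c}(y')G_{a,b}(y)^T$. Applying (1) twice gives
$$\mathbb E_EZ\preceq V:=(1+4\eta)^{c-a-2}V_a .$$
Each $Z$ arising from $E$ is PSD, so it vanishes on $\ker V$. For the analysis only, restrict to the range of $V$ and put $\hat Z=V^{-1/2}ZV^{-1/2}$. Then $\mathbb E_E\hat Z\preceq I$ and $\mathbb E_E\operatorname{tr}\hat Z\le D$.

*Truncate.* Keep only the strings with $Z\preceq(D/\eta)V$, and call the resulting list $E'$. By Markov's inequality, at most an $\eta$ fraction is deleted. On $E'$ we have $\|\hat Z\|_F^2\le D^3/\eta^2$.

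*Thin.* For each $(\alpha,\beta)\in\mathbb F_p^2$, form a candidate list from the entries of $E'$ in positions
$$((\alpha+\beta j)\bmod p)\bmod|E'|,\qquad j=1,\dots,N.$$
For random $(\alpha,\beta)$, these $N$ samples are pairwise independent and identically distributed. Each position has probability at most $1/|E'|+1/p\le(1+\eta)/|E'|$. By positivity, one sample satisfies
$$\mathbb E\hat Z\preceq\tfrac{1+\eta}{1-\eta}I\preceq(1+3\eta)I .$$
The average of the $N$ samples has expected squared Frobenius distance at most $D^3/(\eta^2N)=\eta^2$ from this mean. Hence, on some candidate list, the average of $Z$ is $\preceq(1+4\eta)V$. Test all candidates in parallel and take the first that passes. This gives (1) for $(a,c]$.

There are $O(\log m)$ levels. Only sign strings pass between levels, and all tests are exact by (F1). ∎

Giliberti and Harris thin by lattice rounding, which saves processors. Pairwise independence suffices for membership in NC.

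## 4. A sample space for matrix concentration

Put $\Lambda(m,n)=32\lceil\log_22m\rceil\lceil\log_216n\rceil$.

**Proposition 5.** Given rational symmetric $n\times n$ matrices $A_1,\dots,A_m$ with $\sum A_t^2\preceq I$, one can compute in NC a list $\mathcal Y$ of sign vectors such that:

1. $\mathcal Y$ is invariant under $y\mapsto-y$.
2. $\mathbb E_{\mathcal Y}\,yy^T\preceq2I$. Hence $\mathbb E_{\mathcal Y}\,y^T\Gamma y\le2\operatorname{tr}\Gamma$ for every $\Gamma\succeq0$.
3. $\|A(y)\|\le\Lambda(m,n)$ for every $y\in\mathcal Y$.

Let $\ell=\lceil\log_22m\rceil$, $K=\lceil\log_216n\rceil$ and $\hat A_t=A_t/(4\ell)$. For a sign vector $y$, define the entire function
$$F(z)=e^{zy_1\hat A_1}\cdots e^{zy_m\hat A_m}=\sum_{k\ge0}F_kz^k .$$
Its coefficients are real matrices, and $F_1=A(y)/(4\ell)$.

**Lemma 6.** For uniformly random signs, $\sum_k\mathbb E\|F_k\|_F^2\le4n/3$.

*Proof.* By Parseval's identity it suffices to show $\mathbb E\|F(z)\|_F^2\le4n/3$ when $|z|=1$.

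On $\mathbb C^{n\times n}$ with the Frobenius inner product, define the operator $N_tX=z\hat A_tX+\bar zX\hat A_t$. Then $F(z)F(z)^*=e^{y_1N_1}\cdots e^{y_mN_m}(I)$. By independence,
$$\mathbb E\|F(z)\|_F^2=\langle I,\mathcal T(I)\rangle\le n\|\mathcal T\|,\qquad \mathcal T=\cosh N_1\cdots\cosh N_m .$$
For every $X$,
$$\sum_t\|N_tX\|_F^2\le2\sum_t\big(\|\hat A_tX\|_F^2+\|X\hat A_t\|_F^2\big)\le\frac{\|X\|_F^2}{4\ell^2}.$$
The same holds for the adjoints $N_t^*$, which are obtained by exchanging $z$ and $\bar z$.

Write $\cosh N_t=\mathrm{Id}+N_tM_t$, where $M_t=\psi(N_t)N_t$ and $\psi(w)=(\cosh w-1)/w^2$. Since $\|N_t\|\le1$, the power series of $\psi$ gives $\|\psi(N_t)\|\le1$. So the block row $\mathbf N=(N_1,\dots,N_m)$ and the block column $\mathbf M$ with entries $M_t$ both have norm at most $1/(2\ell)$.

Let $\mathbf U$ be the strictly upper block-triangular part of $\mathbf{MN}$. Its blocks are $M_sN_t$ for $s<t$. Expanding the ordered product gives
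$$\mathcal T=\mathrm{Id}+\sum_{k\ge0}\mathbf N\mathbf U^k\mathbf M .$$

We bound $\mathbf U$ by the classical dyadic argument for triangular truncation. Classify the pairs $s<t$ by the most significant bit in which $s-1$ and $t-1$ differ. There are at most $\ell$ classes. Each class is a union of rectangles with disjoint row sets and disjoint column sets, so it contributes an operator of norm at most $\|\mathbf{MN}\|$.

Thus $\|\mathbf U\|\le\ell/(4\ell^2)\le1/4$, and $\|\mathcal T\|\le1+\frac14\cdot\frac43=\frac43$. ∎

The next lemma turns polynomial bounds on the first $K$ coefficients into a logarithmic bound on $F_1$.

**Lemma 7.** If $\|F_k\|^2\le8n(K+1)$ for all $k\le K$, then $\|F_1\|\le8K$.

*Proof.* Let $P(z)=\sum_{k\le K}F_kz^k$. For real $s$,
$$P(is)P(is)^*=\sum_{j,k\le K}(is)^j(-is)^kF_jF_k^T .$$
We have $F(z)F(-z)^T=I$ identically, so the terms with $j+k\le K$ sum to $I$. For $|s|\le1/4$, the other terms have total norm at most
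$$8n(K+1)^3\,4^{-(K+1)}\le16n\,2^{-K}\le1 .$$
Here we used $r^3\le4\cdot2^r$ for positive integers $r$. Therefore $\|P(is)\|\le2$ for $|s|\le 1/4$.

For a real unit vector $v$, apply (F2) to $f(s)=\operatorname{Im}\,v^TP(is/4)v$. This gives $|v^TF_1v|/4\le2K$. Since $F_1$ is symmetric, the lemma follows. ∎

*Proof of Proposition 5.* Let $S$ be the nilpotent shift matrix of order $K+1$. The matrices $G'_t(y_t)=\exp(y_tS\otimes\hat A_t)$ are rational, because the series terminates. Their product is $G'(y)=\sum_{k\le K}S^k\otimes F_k$. Hence
$$\|G'(y)\|_F^2=\sum_{k\le K}(K+1-k)\|F_k\|_F^2. \tag{2}$$
Let $G''_t(y_t)$ be the $m\times m$ identity matrix with its $t$-th diagonal entry replaced by $y_t$.

Apply Proposition 4 with $G_t=G'_t\oplus G''_t$ and $W=I\oplus\mathbf 1\mathbf 1^T$. Then $G(y)WG(y)^T=G'(y)G'(y)^T\oplus yy^T$. By (2) and Lemma 6, the resulting list satisfies
$$\mathbb E\|G'(y)\|_F^2\le2n(K+1),\qquad\mathbb E\,yy^T\preceq\tfrac32I .$$

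Keep only those $y$ with $\|G'(y)\|_F^2\le8n(K+1)$. At least three quarters remain, so property 2 holds. By (2) and Lemma 7, each remaining $y$ has $\|A(y)\|\le4\ell\cdot8K=\Lambda(m,n)$. Finally, append the negation of every entry. ∎

## 5. Partial colouring in polylogarithmically many steps

In the following walk, the loss $\Lambda$ affects only the step length. It does not appear in the final bound.

**Proposition 8.** Let $A_1,\dots,A_m$ be rational PSD $n\times n$ matrices with $\sum A_i\preceq I$ and $m\ge n$. In NC one can compute $x\in[-1,1]^m$, with at least $m/2$ coordinates equal to $\pm1$, such that
$$\|A(x)\|\le C_0\sqrt{n/m},\qquad C_0=22000 .$$
The coordinates of $x$ have a common denominator bounded by $\operatorname{polylog}(m)$.

*Proof.* Set
$$d=2n,\qquad s=\lfloor\sqrt{m/n}\rfloor,\qquad C_i=s(A_i\oplus-A_i),\qquad P_i=s(A_i\oplus A_i).$$
Then $\sum P_i\preceq sI$. Also set
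$$Q=\lceil\log_23d\rceil,\qquad\kappa=2Q^2,\qquad\Lambda_1=6\Lambda(m,d),\qquad\gamma=\frac1{500(\kappa\Lambda_1)^3}.$$
Note that $Q\ge3$ and $\Lambda_1\ge448$.

The state is a pair $(x,u)$ with $x\in[-1,1]^m\cap\gamma\mathbb Z^m$ and $Y=uI-C(x)\succ0$. Define
$$\Phi(Y)=\sum_{q=1}^Q\frac{\operatorname{tr}Y^{-q}}{q!},\qquad\Psi(x,u)=\frac{\Phi(Y)}d-\frac{\|x\|_2^2}m .$$
Start at $(x,u)=(0,1)$, where $\Psi<2$.

**Claim.** Suppose $\Psi\le2$ and fewer than $m/2$ coordinates are $\pm1$. Then in NC we can find a new state in which $u$ is larger by $448\gamma^2$ and $\Psi$ is smaller by at least $\gamma^2/8$.

The claim implies the proposition. Since always $\Psi\ge-1$, there are at most $24/\gamma^2$ steps, and every state has short bit length. At the end $u\le1+448\cdot24=10753$. The condition $Y\succ0$ gives $s\|A(x)\|<u$, and $s\ge\frac12\sqrt{m/n}$.

To prove the claim, put $R=Y^{-1}$ and $\Phi=\Phi(Y)$. From $\Psi\le2$ we get $\Phi\le3d$, and so
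$$\|R\|\le(3d\,Q!)^{1/Q}\le2Q .$$

**Step 1: expansion of the potential.** Let $\Delta$ be symmetric with $\kappa\|\Delta\|\le1/2$. Then $Y-\Delta\succ0$ and $(Y-\Delta)^{-1}=\sum_{j\ge0}(R\Delta)^jR$.

The part of $\operatorname{tr}(Y-\Delta)^{-q}$ of degree $k$ in $\Delta$ is a sum of $\binom{q+k-1}k\le q^k$ traces. Each contains $q+k$ copies of $R$ and $k$ copies of $\Delta$. By (F3) and $q\|R\|\le\kappa$, the degree-$k$ part of $\Phi(Y-\Delta)$ is at most $(\kappa\|\Delta\|)^k\Phi$ in absolute value. Therefore
$$\Phi(Y-\Delta)\le\Phi+\mathcal L(\Delta)+H(\Delta,\Delta)+2(\kappa\|\Delta\|)^3\Phi, \tag{3}$$
where the linear and quadratic parts are given by
$$\mathcal L(\Delta)=\sum_{b=2}^{Q+1}\frac{\operatorname{tr}(R^b\Delta)}{(b-2)!},\qquad H(\Delta,\Delta')=\sum_{\substack{a,b\ge1\\3\le a+b\le Q+2}}\frac{\operatorname{tr}(R^a\Delta R^b\Delta')}{2\,(a+b-3)!}.$$
The form $H$ is symmetric. It is PSD because $\operatorname{tr}(R^a\Delta R^b\Delta)=\|R^{a/2}\Delta R^{b/2}\|_F^2$. The same use of (F3) gives
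$$|H(\Delta,\Delta')|\le\kappa^2\|\Delta\|\|\Delta'\|\Phi. \tag{4}$$

**Step 2: the coordinates that move.** Let $h=\sum_{a=0}^QR^a/a!$, so that $\operatorname{tr}h\le4d$. Then $\sum_i\operatorname{tr}(hP_i)\le8sn$. Hence at most $s^2n/4\le m/4$ indices have $\operatorname{tr}(hP_i)>32/s$. Let
$$J=\{i:\ |x_i|<1,\ \operatorname{tr}(hP_i)\le32/s\}.$$
Then $|J|\ge m/4$, and
$$\operatorname{tr}(R^aP_i)\le32\,a!/s\qquad(i\in J,\ 0\le a\le Q). \tag{5}$$
The case $a=0$ gives $\sum_JC_i^2=\sum_JP_i^2\preceq(32/s)\sum_JP_i\preceq32I$.

Apply Proposition 5 to $(C_i/6)_{i\in J}$, and extend the resulting vectors by zero outside $J$. We obtain a list $\mathcal Y$ on which $\|C(y)\|\le\Lambda_1$.

**Step 3: the quadratic term.** The matrix $R$ is block diagonal, so
$$\operatorname{tr}(R^aC_iR^bC_i)=\operatorname{tr}(R^aP_iR^bP_i)\le\operatorname{tr}(R^aP_i)\operatorname{tr}(R^bP_i).$$
The inequality is $\operatorname{tr}(XX')\le\operatorname{tr}X\operatorname{tr}X'$ for the PSD matrices $X=P_i^{1/2}R^aP_i^{1/2}$ and $X'=P_i^{1/2}R^bP_i^{1/2}$.

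By symmetry, we may restrict the sum defining $H$ to $a\le b$ at the cost of a factor 2. In that range, $a\le Q$ and $2\le b\le Q+1$. Bound the first factor by (5), and use $\sum_i\operatorname{tr}(R^bP_i)\le s\operatorname{tr}R^b$ for the second. This gives
$$\sum_{i\in J}H(C_i,C_i)\le32\sum_{b=2}^{Q+1}\operatorname{tr}R^b\sum_{a=1}^b\frac{a!}{(a+b-3)!}=32\sum_{b=2}^{Q+1}\frac{\operatorname{tr}R^b}{(b-2)!}\sum_{a=1}^b\frac a{\binom{a+b-3}{a-1}}.$$
For $2\le a\le b$ we have $\binom{a+b-3}{a-1}\ge\binom{2a-3}{a-1}\ge2^{a-2}$. The last inner sum is therefore at most $1+\sum_{a\ge2}a2^{2-a}=7$.

Now apply property 2 of $\mathcal Y$ to the PSD matrix $(H(C_i,C_j))_{i,j\in J}$:
$$\mathbb E_{\mathcal Y}H(C(y),C(y))\le2\cdot32\cdot7\,\mathcal L(I)=448\,\mathcal L(I). \tag{6}$$

**Step 4: the move.** For $y\in\mathcal Y$, consider $(x+\gamma y,\ u+448\gamma^2)$. The new $x$ lies in $[-1,1]^m$, because $1/\gamma$ is an integer and only coordinates in $J$ move. The new $Y$ is $Y-\Delta$, where
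$$\Delta=\gamma C(y)-448\gamma^2I,\qquad\|\Delta\|\le2\gamma\Lambda_1\le1/(2\kappa).$$
So every candidate is a valid state. By (4),
$$H(\Delta,\Delta)\le\gamma^2H(C(y),C(y))+3\gamma^3\kappa^2\Lambda_1^2\Phi .$$
Since $\mathbb Ey=0$, we have $\mathbb E\mathcal L(\Delta)=-448\gamma^2\mathcal L(I)$, which cancels the contribution of (6). Thus (3) gives
$$\mathbb E\,\Phi(Y-\Delta)-\Phi\le19\gamma^3(\kappa\Lambda_1)^3\cdot3d\le d\gamma^2/8 .$$
Also
$$\mathbb E\|x+\gamma y\|_2^2-\|x\|_2^2=\gamma^2|J|\ge\gamma^2m/4 .$$
So $\Psi$ decreases by at least $\gamma^2/8$ on average over $\mathcal Y$. It is a rational function, so we evaluate it exactly on all candidates and take a minimizer. This proves the claim. ∎

## 6. Proof of Theorem 1

**Rational normalization.** If $B=0$, output $w=0$. Otherwise, find a set $\mathcal I$ indexing a basis of the columns of $B$, by computing the ranks of all column prefixes in parallel. Then $\mathbb R^n=\mathbb R^{\mathcal I}\oplus\ker B$, and every $B_i$ vanishes on $\ker B$. It therefore suffices to sparsify the principal submatrices indexed by $\mathcal I$. So assume $B\succ0$.

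Let $B^{(j)}$ be the leading $j\times j$ submatrix of $B$. Let $t_j$ be $(B^{(j)})^{-1}e_j$, padded with zeros. Then $t_i^TBt_j=0$ for $i<j$. Scale each $t_j$ by a power of two so that $t_j^TBt_j\in[1/8,1/2]$.

Let $T$ have columns $t_j$, and put $A_i=T^TB_iT$ and $\bar A=\sum A_i$. Then $T$ is invertible and
$$\tfrac18I\preceq\bar A\preceq\tfrac12I .$$
It now suffices to find a sparse $w\ge0$ with $\|A(w)-\bar A\|\le\varepsilon/8$.

**Iteration.** Let $C=(64C_0)^2$ and start with $w=\mathbf 1$. While the support of $w$ has size $k>Cn/\varepsilon^2$, do the following.

1. Apply Proposition 8 to the $k$ matrices $w_iA_i$ with $w_i>0$.
2. Negate $x$ if necessary, so that at least $k/4$ coordinates equal $-1$.
3. Replace each such $w_i$ by $w_i(1+x_i)$.

A round keeps $w\ge0$, reduces the support to at most $3k/4$, and changes $A(w)$ by at most $C_0\sqrt{n/k}$ in norm. After any number of rounds, summing backwards from the latest one, the total change is at most
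$$C_0\frac\varepsilon{\sqrt C}\sum_{j\ge0}(3/4)^{j/2}\le\frac{8C_0\varepsilon}{\sqrt C}=\frac\varepsilon8 .$$
By induction, $A(w)\preceq I$ throughout, so every call to Proposition 8 is legitimate. The final $w$ is an ε-sparsifier of size at most $Cn/\varepsilon^2$.

There are $O(\log m)$ rounds, and each adds $O(\log\log m)$ bits to each weight. The algorithm is therefore in NC. ∎

## 7. Proof of Theorem 2

**(a)** Let $\sigma^2=\|\sum A_i^2\|$, which we may assume is positive. Let $L=\lceil\log_22n\rceil$ and $\ell=\lceil\log_22m\rceil$. By parallel PSD tests, find $\theta\in2^{\mathbb Z}$ with $L/4<\theta^2\sigma^2\le L$. Put
$$\tilde C_i=\theta(A_i\oplus-A_i),\qquad C_i=\tilde C_i(I+81\tilde C_i^2)^{-1}.$$
For real $t$, the number $c=t/(1+81t^2)$ satisfies $|c|\le1/18$, $c^2\le t^2$ and $|t-c|\le4.5t^2$. Hence, for all sign vectors $x$,
$$\|C_i\|\le\tfrac1{18},\qquad\sum C_i^2\preceq LI,\qquad\|\tilde C(x)-C(x)\|\le4.5L. \tag{7}$$
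Each $C_i$ still has the form $X\oplus-X$.

For $x\in[-1,1]^m$ define
$$M(x)=C(x)+9\sum_i(1-x_i^2)C_i^2,\qquad r(x)=1+\sum_i(1-x_i^2),$$
$$\Psi(x)=\ln\operatorname{tr}e^{M(x)}+\ell^{-1}\ln r(x).$$
Since $\operatorname{tr}M(x)\ge0$, we have $\Psi\ge0$. Also $\Psi(0)\le\ln2n+9L+1\le11L$.

We walk from $0$ on the grid $\gamma\mathbb Z^m$, where $\gamma=1/(4L\Lambda(m,2n))$. While $J=\{i:|x_i|<1\}$ is nonempty, put
$$D_i=C_i-18x_iC_i^2,\qquad\Sigma=\sum_{i\in J}C_i^2 .$$
By (7), $D_i^2\preceq4C_i^2$. So Proposition 5 applies to $(D_i/2L)_{i\in J}$. For $y$ in the resulting list,
$$\Delta:=M(x+\gamma y)-M(x)=\gamma D(y)-9\gamma^2\Sigma,\qquad\|\Delta\|\le\tfrac12+9\gamma^2L\le1 .$$

Property 2, applied to the quadratic forms $y\mapsto\|D(y)v\|_2^2$, gives $\mathbb E\,D(y)^2\preceq8\Sigma$. Since $81\gamma^2L\le1$,
$$\mathbb E(\Delta+\Delta^2)\preceq-9\gamma^2\Sigma+8\gamma^2\Sigma+81\gamma^4\Sigma^2\preceq0 .$$
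By (F4) and $e^\Delta\preceq I+\Delta+\Delta^2$, the expectation of $\operatorname{tr}e^M$ does not increase. Moreover, $|J|\ge r(x)/2$, so
$$\mathbb E\,r(x+\gamma y)=r(x)-\gamma^2|J|\le(1-\gamma^2/2)\,r(x).$$
By Jensen's inequality, $\Psi$ decreases by at least $\gamma^2/(2\ell)$ on average.

Evaluate $\Psi$ on all candidates to additive error $\gamma^2/(8\ell)$. This is in NC by Taylor approximation, because $\|M(x)\|\le m$ and $\operatorname{tr}e^M\ge1$. The apparent minimizer decreases $\Psi$ by at least $\gamma^2/(4\ell)$.

After at most $44L\ell/\gamma^2$ steps, $x$ is a sign vector. Then $\|C(x)\|=\lambda_{\max}(M(x))\le\Psi(x)\le11L$. By (7), $\|A(x)\|\le15.5L/\theta\le31\sigma\sqrt L$.

**(b)** We use the bit-by-bit rounding of Beck and Spencer. Round $p$ down to multiples of $2^{-\ell}$. This costs at most 1 in norm and does not increase $\mu$.

For $j=\ell,\dots,1$, consider the indices for which $p_i$ is an odd multiple of $2^{-j}$. Apply (a) to the corresponding matrices $A_i\oplus A_i^2$, and add $2^{-j}x_i$ to $p_i$. The final vector lies in $\{0,1\}^m$.

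Let $\mu^*$ be the largest value of $\|\sum p_iA_i^2\|$ during this process, and let $L'=\lceil\log_24n\rceil$. At stage $j$, the squares of the matrices passed to (a) sum to a matrix of norm at most $2^j\mu^*$. So both $\sum p_iA_i$ and $\sum p_iA_i^2$ move by a total of at most
$$31\sqrt{\mu^*L'}\sum_{j\ge1}2^{-j/2}\le75\sqrt{\mu^*L'} .$$
In particular, $\mu^*\le\mu+75\sqrt{\mu^*L'}$. Hence $\mu^*=O(\mu+L')$, and (b) follows. ∎

## 8. Proof of Theorem 3

We derandomize the Lovett–Meka walk. Only the diagonal case of Proposition 5 is needed.

Assume $n\ge2$. Put $\rho=1/\lceil\log_22n\rceil$ and $\gamma=\rho/\Lambda(n,2n)$. Start at $x=0$, and call coordinate $i$ *alive* if $|x_i|<1-\rho$.

**A phase.** A phase starts at a point $x^0$ whose alive set $J$ has size $k\ge1$. It moves only the coordinates in $J$, and ends once more than $k/8$ of them are dead.

Let $v_j$ be row $j$ of $A$, restricted to $J$ and divided by $\lceil\sqrt k\rceil$. Thus $\|v_j\|_2\le1$. Put $\xi_j=\langle v_j,x_J-x^0_J\rangle$ and
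$$\Psi=\ln\Big(\frac1n\sum_j\cosh\xi_j\Big)+6\Big(1-\frac{\|x_J\|_2^2}k\Big).$$
Both terms are nonnegative, and initially $\Psi\le6$.

Call row $j$ *tight* if $|\xi_j|\ge\lambda:=9+\lceil\log_2(n/k)\rceil$. While $\Psi\le6$, at most $ne^6/\cosh\lambda\le k/8$ rows are tight.

**A step.** Let $\Pi$ be the orthogonal projection of $\mathbb R^J$ onto the vectors that vanish on dead coordinates and are orthogonal to all tight $v_j$. Then $\operatorname{tr}(I-\Pi)\le k/4$.

For $i\in J$, form the diagonal matrix with entries $(\Pi w)_i$, where $w$ ranges over the $v_j$ and the coordinate vectors of $\mathbb R^J$. The squares of these matrices sum to at most $I$. Proposition 5 gives a list on which $|\langle w,\gamma\Pi y\rangle|\le\rho$ for all these $w$.

So the move $x_J\mapsto x_J+\gamma\Pi y$ stays in the cube. It changes each $\xi_j$ by a symmetric random variable $\zeta_j$ with $|\zeta_j|\le1$ and $\mathbb E\zeta_j^2\le2\gamma^2$. Consequently,
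$$\mathbb E\cosh(\xi_j+\zeta_j)=\cosh\xi_j\cdot\mathbb E\cosh\zeta_j\le(1+2\gamma^2)\cosh\xi_j .$$
Also
$$\mathbb E\|\Pi y\|_2^2=k-\mathbb E\,y^T(I-\Pi)y\ge k/2 .$$
Hence $\Psi$ changes on average by at most $2\gamma^2-3\gamma^2=-\gamma^2$.

Evaluating $\Psi$ to error $\gamma^2/4$ finds a move that decreases it by at least $\gamma^2/2$. A phase therefore has at most $12/\gamma^2$ steps. Tight rows do not move, so $|\xi_j|\le\lambda+1$ throughout.

**Summing the phases.** Each phase multiplies $k$ by at most $7/8$. After $O(\log n)$ phases no coordinate is alive, and
$$\|Ax\|_\infty\le\sum_{\text{phases}}O\big(\sqrt k\log(2n/k)\big)=O(\sqrt n).$$
Each $\Pi$ is determined by a submatrix of the input and a set of coordinates. Thus $x$ is a sum of polylogarithmically many vectors of polynomial bit length.

**Final rounding.** Write $x_i=s_i(1-2p_i)$ with $s_i=\pm1$ and $0\le p_i\le\rho/2$. Apply Theorem 2(b) to the diagonal matrices formed from $s_i$ times column $i$ of $A$. Here $\mu\le\rho n/2$. Output the signs $s_i(1-2z_i)$. The added discrepancy is $O(\sqrt{\rho n\log n}+\log n)=O(\sqrt n)$. ∎

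## 9. Scope

These theorems establish membership in NC, with size and discrepancy bounds that are optimal up to constants in the worst case. The exponents are large and I have not optimized them. For example, Proposition 8 takes $O(\log^{24}m)$ steps. I do not claim near-linear work or logarithmic space.
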